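\documentclass[10pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,booktabs}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\mult}{mult}

\title{A negative answer to Arnold's question on stable equivalence to Newton non-degenerate functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Arnold asked whether every function with an isolated critical point is stably equivalent to a function that is non-degenerate for its Newton polyhedron.
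We give an explicit counterexample in three variables, with Milnor number 243.
No function stably equivalent to it satisfies even Kouchnirenko's formula for the Milnor number.
For functions of two variables, we prove that this formula can always be achieved.
\end{abstract}

\section{Introduction}\label{sec:intro}

In 1976, Kouchnirenko~\cite{kou} expressed the Milnor number of a function in terms of its Newton polyhedron, and Varchenko~\cite{var} did the same for the zeta function of the monodromy.
These formulas, like much later work (see for instance~\cite{lps}), require the function to be non-degenerate.
Many functions are degenerate in every system of coordinates.
Some of them become non-degenerate when a quadratic form in new variables is added.
For example, $(y^2-x^3)^2-x^5y+uv$ can be transformed into the non-degenerate polynomial $u^2-x^5y+v(u-y^2+x^3)$.
In 1975, Arnold asked whether this is possible for every isolated critical point~\cite[Problem~1975-3]{arn}.
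The closest earlier work is that of Stevens~\cite{ste}.
He developed the above substitution into a general method, applied it to irreducible plane curves, and found examples on which it fails.
He conjectured that these are counterexamples.
To our knowledge, no function over $\C$ has been proved to be one.
The difficulty is that there is no bound on the number of new variables.

We will show that the answer is negative.
The idea comes from Bod's classification~\cite{bod} of algebraic $\A$-hypergeometric functions, which builds on a criterion of Beukers~\cite{beu}.
She shows that finiteness of the monodromy passes from a configuration $\A$ to the subconfigurations in a triangulation, and that each unimodular simplex carries at most one apex point~\cite[Proposition~2.6 and Lemma~2.7]{bod}.
We apply this to a summand of the cohomology of a family of hypersurfaces, instead of to a whole hypergeometric system.
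A summand that does not vary has finite monodromy and passes to a single simplex.
There it is forced to have complex multiplication.
It then remains to construct a singularity with an elliptic curve that cannot vary and has no complex multiplication.

We first fix the terminology.
By a \emph{function} we mean a holomorphic germ $f\colon(\C^n,0)\to(\C,0)$ with an isolated critical point at $0$.
Its Milnor number is $\mu(f)$, and $\m$ is the maximal ideal.

\begin{defn}
Two functions are \emph{equivalent} if they differ by a holomorphic change of coordinates.
They are \emph{stably equivalent} if they become equivalent after adding to each a sum of squares of new variables.
\end{defn}

Adding an element of $\m^{\mu(f)+2}$ to $f$ gives an equivalent function~\cite{gls}.
We refer to this as finite determinacy.

\begin{defn}
Let $F=\sum c_ax^a$.
Its \emph{support} is the set of all $a$ with $c_a\neq0$, and its \emph{Newton polyhedron} is the convex hull of the sets $a+\R^n_{\geq0}$, with $a$ in the support.
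We call $F$ \emph{convenient} if this polyhedron meets all coordinate axes.
We call $F$ \emph{non-degenerate} if, for each compact face $\tau$, the polynomial $F_\tau=\sum_{a\in\tau}c_ax^a$ has no critical points in $(\C^*)^n$.
\end{defn}

Since $F_\tau$ is quasi-homogeneous of positive degree, its critical points lie on $F_\tau=0$.
By Bertini's theorem, the general polynomial with a given support is therefore non-degenerate.

For convenient $F$, the \emph{Newton number} is $\nu(F)=\sum_{k=0}^n(-1)^{n-k}k!\,v_k$.
Here $v_0=1$, and $v_k$ is the total $k$-dimensional volume under the Newton polyhedron in the $k$-dimensional coordinate subspaces.

\begin{thm}[{\cite{kou}}]\label{thm:kou}
If $F$ is convenient, then $\mu(F)\geq\nu(F)$.
Equality holds if $F$ is also non-degenerate.
\end{thm}

We call a convenient polynomial \emph{numerically non-degenerate} if $\mu(F)=\nu(F)$.
It is enough to work with this weaker notion:

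\begin{prop}\label{prop:numerical}
\begin{enumerate}
\item[(a)] Every non-degenerate function is equivalent to a numerically non-degenerate polynomial.
\item[(b)] A convenient polynomial $F$ is numerically non-degenerate if and only if $\mu(F)$ does not change under small perturbations of its non-zero coefficients.
In particular, if $F$ is numerically non-degenerate, then so is $F+y^2$ for a new variable $y$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Let $F$ be non-degenerate and $k\geq\mu(F)+2$.
Then $F'=F+\sum\varepsilon_ix_i^k$ is equivalent to $F$, and it is convenient for general $\varepsilon$.
A face polynomial of $F'$ either is a face polynomial of $F$ or involves some $\varepsilon_i$.
In the second case its zero set in the torus is smooth for general $\varepsilon$, by Sard's theorem.
So $F'$ is non-degenerate.
Truncating $F'$ in high degree changes neither its equivalence class nor its face polynomials.
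Now apply Theorem~\ref{thm:kou}.

(b) A small perturbation $F'$ has the same Newton polyhedron, so $\nu(F)\leq\mu(F')\leq\mu(F)$.
For general $F'$ the first inequality is an equality.
\end{proof}

We can now state our result.

\begin{thm}\label{thm:main}
Every function of at most $2$ variables is stably equivalent to a numerically non-degenerate polynomial.

The function
\begin{equation}\label{eq:f}
f=xyz(y-z)\bigl(x(x-3z)^2+3xyz-8y^2z\bigr)+x^8+y^8+z^8
\end{equation}
has Milnor number $243$ and is not stably equivalent to a numerically non-degenerate polynomial.
In particular, it is not stably equivalent to a non-degenerate function.
The same holds for all sufficiently small deformations of $f$ with constant Milnor number.
\end{thm}

In Section~\ref{sec:families} we use triangulations to find out which Hodge structures can stay constant in a family of hypersurfaces with given support.
In Section~\ref{sec:fixed} we derive from this a condition that every stably non-degenerate function satisfies.
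Functions of at most 2 variables are treated in Section~\ref{sec:two}, which is independent of these two sections.
In Section~\ref{sec:three} we show that \eqref{eq:f} violates the condition.
There we also obtain a counterexample from every curve over $\overline\Q$ whose Jacobian is not of CM type.

\section{Constant parts of $\A$-hypergeometric families}\label{sec:families}

All cohomology groups and Hodge structures have rational coefficients.

\begin{defn}
Let $V$ be a simple polarizable Hodge structure.
It \emph{occurs} in a mixed Hodge structure $H$ if some Tate twist of $V$ is a subquotient of $H$.
It \emph{occurs} in a variety $X$ if it occurs in $H^i_c(X)$ for some $i$.
It is of \emph{CM type} if its Mumford--Tate group is commutative.
\end{defn}

For an elliptic curve $E$, the Hodge structure $H^1(E)$ is of CM type if and only if $E$ has complex multiplication.
In that case $j(E)$ is an algebraic integer.

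Let $X'\subseteq X$ be closed.
By the long exact sequence, if $V$ occurs in one of the three varieties $X$, $X'$ and $X\setminus X'$, then it occurs in a second one.
Moreover, $V$ occurs in $X\times\C^*$ if and only if it occurs in $X$.
We will use these facts without further mention.

For a finite set $\A\subseteq\Z^n$ and $c\in\C^\A$, put
\[
Z_c=\Bigl\{x\in(\C^*)^n\ \Big|\ \sum_{a\in\A}c_ax^a=0\Bigr\}.
\]
The periods of this family are hypergeometric functions for the configuration $\A\times\{1\}$.
We call $Z_c$ \emph{simplicial} if $\A$ is affinely independent and all $c_a$ are non-zero.
Such a hypersurface is smooth, because $\sum c_ax^a\cdot(a,1)$ never vanishes.
We call a subset of a complex manifold \emph{thick} if it is not of measure zero.
A countable union of sets that are not thick is not thick.

\begin{prop}\label{prop:constant}
Suppose that $V$ occurs in $Z_c$ for all $c$ in a thick subset of $\C^\A$.
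Then $V$ occurs in a simplicial hypersurface, and $V$ is of CM type.
\end{prop}

The proof uses three standard lemmas.

\begin{lem}\label{lem:simplex}
If $V$ occurs in a simplicial hypersurface, then $V$ is of CM type.
\end{lem}

\begin{proof}
Let $\A=\{a_0,\dots,a_k\}$.
There are an integer $m$ and an isogeny of tori under which $x^{a_j-a_0}$ pulls back to $y_j^m$ for $1\leq j\leq k$.
After a translation, $Z_c$ is thus the quotient of
\[
\{y\in(\C^*)^k\mid 1+y_1^m+\dots+y_k^m=0\}\times(\C^*)^{n-k}
\]
by a finite group.
So $V$ occurs in the first factor.
By induction on $k$, it occurs in a projective Fermat hypersurface.

The non-primitive cohomology of a Fermat hypersurface is of Tate type.
On the primitive cohomology, the group of diagonal matrices of $m$-th roots of unity acts with eigenspaces of dimension at most 1~\cite{shi}.
The Mumford--Tate group commutes with this action, so it is diagonalizable.
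Hence it is commutative, and so is that of every subquotient.
\end{proof}

\begin{rmk}
The eigenspaces in this proof are indexed by the points of $\frac1m\Z^{k+1}\cap(0,1)^{k+1}$ with integral sum.
Such a point is the unique apex point, in the sense of~\cite{beu,bod}, of its coset in the cone over the simplex.
Its height gives the Hodge type of the eigenspace.
\end{rmk}

\begin{lem}\label{lem:finite}
Let $(X_c)_{c\in B}$ be a smooth projective family over a smooth connected variety.
Suppose that $V$ embeds in $H^i(X_c)$ for all $c$ in a thick set.
Then over some finite \'etale cover of $B$ there is a flat family of embeddings of Hodge structures $V\to H^i(X_c)$.
\end{lem}

\begin{proof}
Fix a lattice and a polarization on $V$.
The spaces $\operatorname{Hom}(V,H^i(X_c))$ form a polarized variation of Hodge structure of weight $0$ with a flat lattice.
On the universal cover of $B$ it has countably many flat integral sections.
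Each of them is a Hodge class on a closed analytic subset.
By thickness, some non-zero section $\varphi$ is a Hodge class everywhere.
Its images under the monodromy are integral Hodge classes of the same length.
The polarization is definite on Hodge classes, so there are only finitely many such images.
Hence $\varphi$ is single-valued on a finite cover.
It is injective because $V$ is simple.
\end{proof}

\begin{lem}\label{lem:special}
Let $Y\to S$ be a morphism from a smooth projective variety to a smooth connected projective curve.
Suppose that over a dense Zariski open subset of $S$ it is smooth and there is a flat family of embeddings of Hodge structures $V\to H^i(Y_s)$.
Then $V$ occurs in every fibre $Y_p$.
\end{lem}

\begin{proof}
By the invariant cycle theorem~\cite[Th\'eor\`eme~4.1.1]{del}, the monodromy invariants in $H^i(Y_s)$ are the image of $H^i(Y)$.
So this image contains $V$.
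A class that vanishes on $Y_p$ vanishes on a neighbourhood of $Y_p$, and hence on $Y_s$ for $s$ near $p$.
The image of $H^i(Y)$ in $H^i(Y_s)$ is therefore a quotient of its image in $H^i(Y_p)$.
\end{proof}

The degeneration in the next proof goes back to Viro.
Its Hodge theory is studied in~\cite{ks}.

\begin{proof}[Proof of Proposition~\ref{prop:constant}]
By Lemma~\ref{lem:simplex}, only the first statement needs proof.
We use induction on $n$.
For $n=0$ the general $Z_c$ is empty, and there is nothing to prove.

Choose a smooth projective fan $\Sigma$ that refines the normal fan of the convex hull of $\A$.
Let $X_c$ be the closure of $Z_c$ in the corresponding toric variety.
There is a dense Zariski open set $B\subseteq(\C^*)^\A$ over which the $X_c$ form a smooth family and meet all torus orbits transversally~\cite{kho}.
The intersection of $X_c$ with a boundary orbit is a hypersurface in a torus of smaller dimension.
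Its coefficients are the $c_a$ with $a$ on a face.
A coordinate projection of a thick set is thick.
So if $V$ occurs in one of these intersections for a thick set of $c$, we are done by induction.
Otherwise $V$ occurs in $X_c$ for a thick set of $c$.
After replacing $V$ by a Tate twist, we can then apply Lemma~\ref{lem:finite} for some $i$.
Let $B'\to B$ be the resulting cover.

Choose $\omega\in\Z^\A$ such that $\sum l_a\omega_a\neq0$ for every non-zero affine relation $l$ on $\A$ with minimal support.
For each $w\in\R^n$, the points $a$ at which $\langle w,a\rangle+\omega_a$ is minimal are then affinely independent.
These sets are the simplices of a triangulation of $\A$.
Fix $c\in B$ and put $c(t)=(c_at^{\omega_a})_{a\in\A}$.
Then $c(t)\in B$ for all but finitely many $t\in\C^*$.
Pull back $B'$ along $t\mapsto c(t)$, and let $S\to\PP^1$ be the smooth completion of a connected component.
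Replacing $\omega$ by a multiple, we may assume that $S$ is unramified over $t=0$.
Let $p\in S$ lie over $0$.

Next, choose a smooth projective fan in $\R^n\times\R$ that refines both the product of $\Sigma$ with the fan of $\PP^1$ and the normal fan of the convex hull of the points $(a,\omega_a)$.
In its toric variety, let $\cZ$ be the closure of the hypersurface
\[
\sum_{a\in\A}c_at^{\omega_a}x^a=0.
\]
It maps to $\PP^1$, and its general fibre $\cZ_t$ maps onto $X_{c(t)}$.
The orbits over $t=0$ belong to the cones whose relative interior contains a vector $(w,1)$.
On such an orbit, the equation of $\cZ$ reduces to the terms for which $\langle w,a\rangle+\omega_a$ is minimal.
So $\cZ$ meets the orbit in a simplicial hypersurface, which is smooth.
It follows that $\cZ$ is smooth along $\cZ_0$, and that $\cZ_0$ is a disjoint union of locally closed simplicial hypersurfaces.

Let $Y$ be a projective resolution of the reduced variety $\cZ\times_{\PP^1}S$ that is an isomorphism over the smooth locus.
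Then $Y_p\cong\cZ_0$.
For general $s\in S$ over $t$, the fibre $Y_s$ is smooth and maps onto $X_{c(t)}$.
So $H^i(X_{c(t)})$ injects into $H^i(Y_s)$, and we get a flat family of embeddings $V\to H^i(Y_s)$.
By Lemma~\ref{lem:special}, $V$ occurs in $\cZ_0$, and hence in one of its simplicial pieces.
\end{proof}

\section{Fixed Hodge structures of non-degenerate functions}\label{sec:fixed}

For a function $f$ of $n\geq2$ variables, let $H(f)$ be the cohomology in degree $n-1$ of the Milnor fibre, with Steenbrink's mixed Hodge structure~\cite{st1}.
We write $[H]$ for the class of $H$ in the Grothendieck group of Hodge structures, which is free on the simple objects.
We put $\LL=[\Q(-1)]$, and $[X]=\sum(-1)^i[H^i_c(X)]$ for a variety $X$.

Let $\pi$ be an embedded resolution of $f$, and let $\sum N_iE_i$ be the divisor of $f\circ\pi$.
Let $E_I^\circ$ be the set of points of $\pi^{-1}(0)$ that lie on $E_i$ exactly for $i\in I$, and let $m_I=\gcd(N_i\mid i\in I)$.
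Locally along $E_I^\circ$ we have $f\circ\pi=gh^{m_I}$ with $g$ a unit.
The equations $w^{m_I}g=1$ define an unramified cover $\widetilde E_I^\circ$ of $E_I^\circ$.

\begin{thm}[{\cite{dl1,dl2,loo}}]\label{thm:dl}
With this notation,
\[
1+(-1)^{n-1}[H(f)]=\sum_{I\neq\emptyset}(1-\LL)^{|I|-1}[\widetilde E_I^\circ].
\]
If $u$ and $v$ are new variables, then $[H(f+uv)]=\LL\cdot[H(f)]$.
\end{thm}

The second statement is a special case of the Thom--Sebastiani theorem.

\begin{defn}
A \emph{$\mu$-constant deformation} of $f$ is a holomorphic family of functions $f_b$, with $b$ in a ball around $0$, such that $f_0=f$ and $\mu(f_b)=\mu(f)$ for all $b$.
A simple polarizable Hodge structure $V$ is \emph{fixed} for $f$ if, for every such deformation, $V$ occurs in $H(f_b)$ for all sufficiently small $b$.
\end{defn}

\begin{lem}\label{lem:stable}
If $V$ is fixed for $f$, then it is fixed for $f+uv$.
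\end{lem}

\begin{proof}
Let $F_b$ be a $\mu$-constant deformation of $f+uv$.
By the Morse lemma with parameters, $F_b$ is equivalent to $f_b+uv$ for small $b$, where $f_b$ is a holomorphic family with $f_0=f$.
Since $\mu(f_b)=\mu(F_b)$, this is a $\mu$-constant deformation.
So $V$ occurs in $H(f_b)$, and by Theorem~\ref{thm:dl} it occurs in $H(F_b)$.
\end{proof}

\begin{thm}\label{thm:obstruction}
Suppose that $f$ is stably equivalent to a numerically non-degenerate polynomial.
Then every Hodge structure that is fixed for $f$ is of CM type.
\end{thm}

\begin{proof}
Let $V$ be fixed for $f$.
We may assume that $V$ is not a Tate twist of $\Q$.
By Proposition~\ref{prop:numerical}(b), adding squares preserves numerical non-degeneracy.
So for some $k$, the function $f+u_1v_1+\dots+u_kv_k$ is equivalent to a numerically non-degenerate polynomial $F$.
By Lemma~\ref{lem:stable}, $V$ is fixed for $F$.

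Let $\A$ be the support of $F$, and put $F_c=\sum_{a\in\A}c_ax^a$.
For $c$ near the coefficient vector of $F$, this is a $\mu$-constant deformation, again by Proposition~\ref{prop:numerical}(b).
Hence there is a thick set of $c$ for which $F_c$ is non-degenerate and $V$ occurs in $H(F_c)$.

Since $F$ is convenient, the normal fan of its Newton polyhedron has a smooth subdivision that leaves the boundary of $\R^n_{\geq0}$ unchanged.
The corresponding toric morphism $\pi$ is an embedded resolution of all these $F_c$ near the origin~\cite{var}.
The fibre $\pi^{-1}(0)$ is a finite union of torus orbits $O$.
Near $O$, the function $F_c\circ\pi$ is the product of a monomial and a polynomial whose restriction to $O$ is a non-zero Laurent polynomial $g_{O,c}$.
The coefficients of $g_{O,c}$ are the $c_a$ with $a$ on a certain compact face.
The strict transform of $F_c=0$ has multiplicity 1 and meets $O$ in $g_{O,c}=0$, so the cover $\widetilde E_I^\circ$ is trivial there.
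Thus the varieties $\widetilde E_I^\circ$ are disjoint unions of hypersurfaces
\[
\{g_{O,c}=0\}\subseteq O\qquad\text{and}\qquad\{w^mg_{O,c}-1=0\}\subseteq\C^*\times O,
\]
where $m$ depends only on $O$.

By Theorem~\ref{thm:dl}, $V$ occurs in one of these hypersurfaces.
There are finitely many of them, so we can take the same one for a thick set of $c$.
The equations for which $V$ occurs, together with their non-zero scalar multiples, form a thick set in the space of Laurent polynomials with the same support.
By Proposition~\ref{prop:constant}, $V$ is of CM type.
\end{proof}

\section{Functions of at most 2 variables}\label{sec:two}

A function of one variable is equivalent to a monomial, so we consider two variables.
We use the substitution of~\cite{ste}, and arrange it so that all coefficients can be varied independently.
The lemmas on monomials below are standard in the theory of splice quotients (see~\cite{oku}).
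We include their proofs.

\begin{defn}
A \emph{marked modification} is a composition $\pi$ of at least one point blow-up over $(\C^2,0)$, together with polynomials $u_1=x_1$, $u_2=x_2$, $u_3,\dots,u_m$, such that:
\begin{itemize}
\item the strict transforms $U_j$ of the $u_j$ are disjoint reduced smooth discs, and the union $D$ of the $U_j$ and the exceptional curves has normal crossings;
\item every exceptional curve meets at least two other components of $D$.
\end{itemize}
The \emph{arms} of an exceptional curve $E$ are the connected components of the closure of $D\setminus E$.
\end{defn}

The blow-up of the origin, with $u_1$ and $u_2$, is a marked modification.
Blowing up a double point of $D$ gives another one.
We write $\dv g$ for the divisor of $g\circ\pi$.
Let $E^*$ be the exceptional cycle whose intersection number is $-1$ with $E$ and $0$ with all other exceptional curves.
If $U_j$ meets $E$, then $\dv u_j=E^*+U_j$.
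In the next three lemmas, a \emph{monomial} is a monomial in $u_1,\dots,u_m$.

\begin{lem}\label{lem:arm}
For each arm $\Delta$ of $E$ there is a monomial $M$ such that $\dv M-E^*$ is effective and supported on $\Delta$.
Its exponents depend only on the weighted dual graph of $D$.
\end{lem}

\begin{proof}
We use induction on the number of exceptional curves in $\Delta$.
If there are none, then $\Delta=U_j$ and we take $M=u_j$.
Otherwise let $Z$ be the fundamental cycle of the exceptional curves in $\Delta$.
Its arithmetic genus satisfies $p_a(Z)\geq0$, while every positive exceptional cycle over a smooth point has $p_a\leq0$~\cite{art}.
From $p_a(Z+E)=p_a(Z)+Z\cdot E-1$ we get $Z\cdot E=1$.
So $E^*+Z$ has intersection number $0$ with the exceptional curves outside $\Delta$, and at most $0$ with those in $\Delta$.
Hence
\[
E^*+Z=\sum_{E'\subseteq\Delta}n_{E'}E'^*\qquad\text{with } n_{E'}\in\Z_{\geq0}.
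\]
Each $E'\subseteq\Delta$ has an arm that does not contain $E$, and this arm lies in $\Delta$.
By induction it has a monomial $M_{E'}$.
We take $M=\prod M_{E'}^{n_{E'}}$.
\end{proof}

\begin{lem}\label{lem:pencil}
Let $M$ and $M'$ be the monomials of two different arms of $E$.
Then $M/M'$ maps $E$ isomorphically to $\PP^1$.
If $p\in E$ is a smooth point of $D$ and $\lambda$ is its image, then $\lambda\in\C^*$, and adding $u_{m+1}=M-\lambda M'$ gives a marked modification with $p\in U_{m+1}$.
\end{lem}

\begin{proof}
The divisors $\dv M-E^*$ and $\dv M'-E^*$ are disjoint.
So $M/M'$ is a holomorphic map to $\PP^1$ near the exceptional divisor.
It has degree 1 on $E$ and degree 0 on the other exceptional curves.
On each of those it therefore takes the value that it has where the corresponding arm meets $E$.
The values $0$ and $\infty$ are also taken at such points.
Hence the fibre over $\lambda$ meets the exceptional divisor only at $p$, and it does so transversally.
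\end{proof}

For an exceptional cycle $Z$, let $I(Z)$ be the ideal of all $g$ with $\dv g\geq Z$.

\begin{lem}\label{lem:span}
For every $N$, each $g\in I(Z)$ is congruent modulo $\m^N$ to a linear combination of monomials in $I(Z)$.
\end{lem}

\begin{proof}
Let $g\neq0$, and let $Z'=\sum n_{E'}E'^*\geq Z$ be the exceptional part of $\dv g$.
All $n_{E'}$ are non-negative integers.
Let $E$ be the first exceptional curve, so that the order along $E$ is the multiplicity.
Take $M$ and $M'$ as in Lemma~\ref{lem:pencil}.
For $E'\neq E$, let $M_{E'}$ be the monomial of an arm of $E'$ that does not contain $E$.
The monomials
\[
M^k(M')^{n_E-k}\prod_{E'\neq E}M_{E'}^{n_{E'}}\qquad(0\leq k\leq n_E)
\]
lie in $I(Z')$.
They restrict to a basis of the sections of $\mathcal O(-Z')$ on $E$, since this line bundle has degree $n_E$.
Subtracting a linear combination of them from $g$ therefore raises the multiplicity.
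The result is again in $I(Z)$, so we can repeat this step.
\end{proof}

\begin{proof}[Proof of the first statement of Theorem~\ref{thm:main}]
Let $f$ be a function of two variables and $\pi$ its minimal embedded resolution with at least one blow-up.
We mark $\pi$ step by step.
Whenever the next centre is a smooth point of $D$, we first turn it into a double point by Lemma~\ref{lem:pencil}.
This gives polynomials
\[
u_j=M_j-\lambda_jM_j'\qquad(3\leq j\leq m),
\]
where $M_j$ and $M'_j$ are distinct non-constant monomials in $u_1,\dots,u_{j-1}$.
Let $Z$ be the exceptional part of $\dv f$.

We claim that $\mult u_j<\mult f$, so that no $u_j$ lies in $I(Z)$.
Let $e(E)$ be the order of $\m$ along $E$.
A branch whose strict transform meets the exceptional divisor transversally at a point of $E$ has multiplicity $e(E)$.
The numbers $e(E)$ do not decrease along a sequence of infinitely near points.
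Each centre of $\pi$ lies on a branch of $f$, so $e(E)$ is at most the multiplicity of some branch.
This proves the claim if $f$ is reducible.
If $f$ is irreducible, the last centre is the intersection of two exceptional curves.
The last curve then has a strictly larger value of $e$ than all the others, and it meets no $U_j$.
So the claim holds in this case too.

By Lemma~\ref{lem:span}, $f\equiv P(u_1,\dots,u_m)$ modulo $\m^N$, where $P$ is a polynomial all of whose monomials lie in $I(Z)$.
By the claim, $P$ has no constant or linear terms.
We take $N\geq\mu(f)+2$ larger than all coefficients of $Z$, and define
\[
G(z,y)=P(z_1,\dots,z_m)+\sum_{j=3}^m y_j\bigl(z_j-M_j(z)+\lambda_jM'_j(z)\bigr).
\]
Use $x_1=z_1$, $x_2=z_2$ and $v_j=z_j-M_j(z)+\lambda_jM_j'(z)$ as coordinates.
Then $P(z)=P(u(x))+\sum v_jh_j$ with $h_j(0)=0$.
Hence
\[
G=P(u(x))+\sum v_j(y_j+h_j),
\]
and $G$ is stably equivalent to $f$.

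Now perturb the coefficients of $G$.
In the same way, the new polynomial is stably equivalent to $\tilde P(\tilde u)$.
Here $\tilde P$ is a perturbation of $P$, and $\tilde u_j$ is a non-zero multiple of $M_j(\tilde u)-\tilde\lambda_jM'_j(\tilde u)$.
The condition on $\lambda$ in Lemma~\ref{lem:pencil} is open.
By induction on the steps of the construction, the $\tilde u_j$ therefore mark a modification with the same dual graph, which depends holomorphically on the coefficients.
The monomials of $\tilde P(\tilde u)$ lie in $I(Z)$, so $\tilde P(\tilde u)$ is a section of $\mathcal O(-Z)$.
Before the perturbation, this section agrees with $f$ on the reduced exceptional divisor.
So it has only simple zeros there, and they are smooth points of that divisor.
This condition is open as well.
Thus $\tilde P(\tilde u)$ has the same embedded resolution graph as $f$, and hence the same Milnor number.

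Finally, let $F=G+\sum z_j^k+\sum y_j^k$, where $k\geq\mu(f)+2$ exceeds the degree of $G$.
Then $F$ is convenient.
By finite determinacy, it is stably equivalent to $f$, and its Milnor number does not change when its coefficients are perturbed.
It is numerically non-degenerate by Proposition~\ref{prop:numerical}(b).
\end{proof}

\begin{rmk}
A general perturbation of $F$ is non-degenerate.
So every function of two variables has arbitrarily small $\mu$-constant deformations that are stably equivalent to non-degenerate functions.
We do not claim that $F$ itself is always non-degenerate.
\end{rmk}

\section{Functions of 3 variables}\label{sec:three}

Our counterexamples are superisolated singularities.
Luengo~\cite{lue} introduced these to carry properties of families of plane curves over to $\mu$-constant deformations, and we use them for the same purpose.

\begin{defn}
Let $f=f_d+f_{d+1}+\cdots$ be the expansion of a function of three variables in homogeneous terms, with $f_d\neq0$.
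Its \emph{tangent curve} is $C=\{f_d=0\}\subseteq\PP^2$.
We call $f$ \emph{superisolated} if $f_{d+1}$ vanishes at no singular point of $C$.
\end{defn}

This condition implies that $C$ is reduced and that the critical point is isolated.
We need the following known results.

\begin{thm}\label{thm:known}
\begin{enumerate}
\item[(a)] \textup{(\cite{lue,alm})} If $f$ is superisolated, then the blow-up of the origin resolves the surface $f=0$, with exceptional curve $C$.
Moreover, $\mu(f)=(d-1)^3+\sum_{p\in C}\mu(C,p)$.
\item[(b)] \textup{(\cite{st2})} Let $f$ be a function of three variables, and let $X$ be the normalization of an irreducible exceptional curve in a resolution of the surface $f=0$.
Then $H^1(X)(-1)$ is a subquotient of $H(f)$.
\item[(c)] \textup{(\cite{fp})} The multiplicity is constant in every $\mu$-constant deformation.
\end{enumerate}
\end{thm}

In (b), $H(f)$ maps onto the second cohomology of the link, whose part of weight 3 is the sum of the spaces $H^1(X)(-1)$.

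\begin{lem}\label{lem:equi}
Let $f_b$ be a $\mu$-constant deformation of a superisolated function with tangent curve $C$.
For small $b$, the function $f_b$ is superisolated and its tangent curve $C_b$ is an equisingular deformation of $C$.
That is, the components of $C$ deform with constant degree and geometric genus, and the singular points persist, with the same local intersection numbers of the components.
\end{lem}

\begin{proof}
By Theorem~\ref{thm:known}(c), $f_b$ has multiplicity $d$.
Among the functions of multiplicity $d$, being superisolated is an open condition.
By Theorem~\ref{thm:known}(a), the sum of the Milnor numbers of $C_b$ is then constant.

All singular points of $C_b$ are close to singular points $p$ of $C$.
The sum of the Milnor numbers of those close to $p$ is at most $\mu(C,p)$, so equality holds for each $p$.
By the non-splitting theorem of Gabrielov, Lazzeri and L\^e~\cite{le}, equality implies that $C_b$ has exactly one singular point close to $p$.
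A family of plane curve germs with constant Milnor number is equisingular: it has a simultaneous normalization, and the branches keep their intersection numbers~\cite[Section~II.2]{gls}.
Over any disc through $0$ in the parameter space, the normalizations of the $C_b$ therefore form a smooth proper family.
Its connected components give the deformations of the components of $C$.
\end{proof}

Now let $C$ be the tangent curve of \eqref{eq:f}.
It consists of the lines $x=0$, $y=0$, $z=0$ and $y=z$ and the cubic $E$ defined by
\[
g=x(x-3z)^2+3xyz-8y^2z.
\]
The restrictions of $g$ to the four lines are
\begin{equation}\label{eq:restrictions}
g|_{x=0}=-8y^2z,\qquad g|_{y=0}=x(x-3z)^2,\qquad g|_{z=0}=x^3,\qquad g|_{y=z}=(x-2z)^3.
\end{equation}

\begin{lem}\label{lem:j}
The cubic $E$ is smooth and has no complex multiplication.
\end{lem}

\begin{proof}
For $z=1$, completing the square gives
\[
8\Bigl(y-\frac{3x}{16}\Bigr)^2=x^3+\alpha x^2+\beta x\qquad\text{with }\alpha=-\frac{183}{32},\quad\beta=9.
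\]
Put $\rho=\alpha^2/\beta=3721/1024$.
Since $\beta\neq0$ and $\rho\neq4$, the curve is smooth.
Its invariant
\[
j(E)=\frac{256(\rho-3)^3}{\rho-4}=-\frac{11^3\cdot59^3}{2^{12}\cdot3\cdot5^3}
\]
is not an algebraic integer.
\end{proof}

The singular points of $C$ can be read off from \eqref{eq:restrictions} and are listed in Table~\ref{tab:sing}.
At a point with $r$ smooth branches whose pairwise intersection numbers add up to $\delta$, the Milnor number is $2\delta-r+1$.

\begin{table}[ht]
\centering
\caption{The singular points of the tangent curve of \eqref{eq:f}}
\label{tab:sing}
\begin{tabular}{lllll}
\toprule
Point & Components & Tangency & Type & $\mu$\\
\midrule
$(0:1:0)$ & $E$,\ \ $x=0$,\ \ $z=0$ & $E\cdot\{z=0\}=3$ & $D_8$ & 8\\
$(0:0:1)$ & $E$,\ \ $x=0$,\ \ $y=0$ & $E\cdot\{x=0\}=2$ & $D_6$ & 6\\
$(2:1:1)$ & $E$,\ \ $y=z$ & $E\cdot\{y=z\}=3$ & $A_5$ & 5\\
$(1:0:0)$ & $y=0$,\ \ $z=0$,\ \ $y=z$ & none & $D_4$ & 4\\
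$(3:0:1)$ & $E$,\ \ $y=0$ & $E\cdot\{y=0\}=2$ & $A_3$ & 3\\
$(0:1:1)$ & $x=0$,\ \ $y=z$ & none & $A_1$ & 1\\
\bottomrule
\end{tabular}
\end{table}

\begin{lem}\label{lem:rigid}
Every equisingular deformation of $C$ is projectively equivalent to $C$.
\end{lem}

\begin{proof}
The deformed curve consists of a cubic $g'=0$, three concurrent lines, and a fourth line that does not pass through their common point.
We choose coordinates in which the lines have the same equations as for $C$.
By the first row of Table~\ref{tab:sing}, we can scale $g'$ so that $g'|_{z=0}=x^3$.
By the first two rows, $g'|_{x=0}$ is a multiple of $y^2z$.
By the second and fifth rows, $g'|_{y=0}=x(x-kz)^2$ with $k\neq0$.
Rescaling $x$ and $g'$, we may assume that $k=3$.
The only cubic monomial that vanishes on all three of these lines is $xyz$, so
\[
g'=x(x-3z)^2+axyz+cy^2z
\]
for some $a,c\in\C$.
By the third row, $g'(x,1,1)=x^3-6x^2+(9+a)x+c$ is a cube.
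It must be $(x-2)^3$, so $a=3$ and $c=-8$.
Hence $g'=g$.
\end{proof}

\begin{proof}[Proof of the remaining statements of Theorem~\ref{thm:main}]
All points in Table~\ref{tab:sing} are real, so $x^8+y^8+z^8$ does not vanish at them.
Hence \eqref{eq:f} is superisolated, and its Milnor number is $6^3+27=243$.

Let $f$ be any superisolated function whose tangent curve is projectively equivalent to $C$.
By Lemmas~\ref{lem:equi} and~\ref{lem:rigid}, the members $f_b$ of a $\mu$-constant deformation of $f$ are of the same kind for small $b$.
By Theorem~\ref{thm:known}(a) and (b), $H^1(E)$ occurs in $H(f_b)$.
So $H^1(E)$ is fixed for $f$.
By Lemma~\ref{lem:j} it is not of CM type.
Theorem~\ref{thm:obstruction} shows that $f$ is not stably equivalent to a numerically non-degenerate polynomial.
By Proposition~\ref{prop:numerical}(a), it is not stably equivalent to a non-degenerate function either.
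This applies to \eqref{eq:f} and to its small $\mu$-constant deformations.
\end{proof}

With more lines, $E$ can be replaced by any curve that is defined over a number field.

\begin{thm}
Let $X$ be a smooth projective curve of positive genus over $\overline\Q$ whose Jacobian is not of CM type.
Then $X$ is the normalization of a component of the tangent curve of a superisolated function that is not stably equivalent to a numerically non-degenerate polynomial.
\end{thm}

\begin{proof}
Let $X'\subseteq\PP^2$ be a birational model over $\overline\Q$, of degree $e$.
Choose $e^2+1$ points of $X'$ in the affine plane with algebraic coordinates.
By von Staudt's constructions (see~\cite{vak}), addition and multiplication of coordinates with respect to a projective frame can be expressed by incidences of lines.
So there is a finite arrangement of lines with the following two properties.
The points of the standard frame and the chosen points are among its intersection points.
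In every nearby arrangement with the same incidences and the same frame, the coordinates of the corresponding points satisfy the same minimal polynomials over $\Q$.

Let $f_d$ define the union of $X'$ and these lines, and let $f=f_d+f_{d+1}$ with $f_{d+1}$ general.
Then $f$ is superisolated.
Consider a small $\mu$-constant deformation.
By Lemma~\ref{lem:equi}, all incidences in the tangent curve persist.
After a projective transformation, the frame does not move.
A polynomial has finitely many roots, so the chosen points do not move either.
The deformation of $X'$ has degree $e$ and passes through $e^2+1$ points of $X'$.
By B\'ezout's theorem it equals $X'$.
By Theorem~\ref{thm:known}(a) and (b), all simple factors of $H^1(X)$ are thus fixed for $f$.
One of them is not of CM type, and Theorem~\ref{thm:obstruction} applies.
\end{proof}

\begin{rmk}
We do not know the smallest Milnor number of a counterexample, and we have not decided the particular examples proposed in~\cite{ste}.
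\end{rmk}

\end{document}
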